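\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\def\Q{\mathbb Q}\def\Z{\mathbb Z}\def\C{\mathbb C}\def\A{\mathbb A}
\def\Qb{\overline{\mathbb Q}}\def\cO{\mathcal O}\def\cS{\mathcal S}
\def\cX{\mathcal X}\def\cE{\mathcal E}\def\sL{\mathscr L}\def\sP{\mathscr P}
\def\p{\mathfrak p}\def\q{\mathfrak q}\def\fa{\mathfrak a}\def\ff{\mathfrak f}
\def\fU{\mathfrak U}\def\ol{\overline}
\def\mot{\mathrm{mot}}\def\dR{\mathrm{dR}}\def\cris{\mathrm{cris}}
\def\Sym{\mathrm{Sym}}\def\Fil{\mathrm{Fil}}\def\Log{\mathrm{Log}}
\def\pol{\mathrm{pol}}\def\Eis{\mathrm{Eis}}\def\Tr{\mathrm{Tr}}

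\begin{document}
\title[$p$-adic Beilinson formula]{$p$-adic Beilinson formula for Hecke motives of imaginary quadratic fields at all primes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

This article concerns the non-critical values of the $p$-adic $L$-functions of an imaginary quadratic field $K$. The $p$-adic Beilinson conjecture of Perrin-Riou \cite{PR} predicts that they arise from complex $L$-values on replacing the Beilinson regulator by the $p$-adic regulator. Bannai and Kings (\cite{BK} Theorem 6.9) proved this for the powers of the Hecke character of a CM elliptic curve over $\Q$, at good ordinary primes $p\geq5$, assuming that the $p$-adic regulator is injective.

Our main theorem (Theorem \ref{thm: main}) proves the formula for \emph{every} $K$, \emph{every} prime $p$ and \emph{every} non-trivial Hecke character of infinity type $(i,j)$ with $i,j\geq0$, with no hypothesis on the regulator. Thus $p$ may be split, inert or ramified, it may be $2$ or $3$, and it may divide the conductor to any power. The $p$-adic $L$-function is characterized by critical values, and lives on a curve along which $j$ is constant. In \S\ref{sec: cyc} we let $j$ vary as well. At an odd non-split prime, the function is analytic in both $i$ and $j$ near every wildly ramified character (Theorem \ref{thm: two}). At an odd prime of good reduction, ordinary or supersingular, we also derive the formula in its original cyclotomic form (Theorem \ref{thm: cyc}).

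The complex conjecture is due to Deninger \cite{Den}. For split $p$, the $p$-adic $L$-function is that of Vishik--Manin and Katz \cite{Ka1}, and its non-critical values were also studied by Coleman--de Shalit \cite{CdS} and Hirotsune \cite{Hi}. Its extended interpolation is the subject of the recent preprint \cite{SV}, whose text was not available to us, and we claim no priority for split $p$. For non-split $p$ and $j=0$, the interpolation of critical values goes back to Katz \cite{Ka2}, Boxall and Schneider--Teitelbaum \cite{ST}. Kings and Sprang \cite{KS} extend it to totally imaginary fields, leaving open the case of varying $j$. Two-variable functions for sufficiently ramified characters were first found by Andreatta and Iovita \cite{AI}, by another method.

The work closest to ours is that of Bannai, Kobayashi and Tsuji \cite{BKT}. For a curve over $K$ with good, possibly supersingular, reduction at $p\geq5$, they express specializations of the syntomic polylogarithm as negative moments of distributions. We take this idea from them. To reach bad primes, we work with the \'etale polylogarithm over arbitrarily ramified fields. We show that it is crystalline by a criterion of Guo and Yang \cite{GY}, and determine its differential equation by a contraction argument.

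We do not prove that the $p$-adic regulator is always non-zero; this would contain the open problem $\zeta_p(3)\neq0$. For fixed $j$ and conductor, we prove it with finitely many exceptions (Corollary \ref{cor: nonzero}). As in \cite{BK}, nothing is asserted about the dimension of motivic cohomology.

\section{The $p$-adic Beilinson conjecture}

We fix $K\subset\Qb\subset\C$, of discriminant $-d$, and an embedding $\Qb\hookrightarrow\C_p$. Let $\p$ be the induced prime of $K$, let $q=N\p$, and let $\A$ be the ring of finite adeles of $K$. A \emph{Hecke character of type $(i,j)$} is a locally constant character $\chi:\A^\times\to\Qb^\times$ with $\chi(y)=y^i\ol y^j$ on $K^\times$. For example, $\mathbf N=|\cdot|^{-1}$ has type $(1,1)$. We write $\chi(\q)$ for the value at a uniformizer if $\chi$ is unramified at $\q$, and put $\chi(\q)=0$ otherwise. We always assume $j\geq0$ and $\chi\neq1$. Let
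$$
L(\chi,s)=\prod_\q(1-\chi(\q)N\q^{-s})^{-1},\qquad \Lambda(\chi)=\lim_{s\to0}\Gamma(s-i)L(\chi,s).
$$
If $i<0$, then $\chi$ is \emph{critical}. If $i\geq0$, then $\chi$ is \emph{non-critical}, and the functional equation gives $\Lambda(\chi)=(-1)^iL'(\chi,0)/i!\neq0$.

Choose $\Omega$ such that $(\C/\Omega\cO_K,dz)$ is defined over $\Qb$, and put
$$
A=|\Omega|^2\sqrt d/2\pi,\qquad \Pi_{i,j}=\Omega^i(\ol\Omega/A)^j=\Omega^{i-j}(2\pi/\sqrt d)^j.
$$
For a fractional ideal $\fa$, the curve $E_\fa=\C/\Omega\fa$ and the de Rham classes $\omega=dz$ and $d\ol z/A$ are defined over $\Qb$. The identity of $\C$ identifies all the motives $H_1(E_\fa)$ with one motive $H$ over $\Qb$. Let $e_1,e_2$ be the basis of $H_\dR$ dual to $dz,d\ol z/A$. Then $\Fil^0H_\dR$ is spanned by $e_2$, and a period $\gamma$ corresponds to $\gamma e_1+(\ol\gamma/A)e_2$. With coefficients in $\Qb$ we have $\Sym^kH=\bigoplus_{i+j=k}H^{i,j}$, where $y\in K^\times$ acts on $H^{i,j}$ by $y^i\ol y^j$. For non-critical $\chi$, the motive $H^{i,j}(1)$ descends to a motive $M_\chi$ over $K$ with $L(M_\chi^\vee(1),s)=L(\chi,s)$, as we recall in \S\ref{sec: class}.

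Let $c\in H^1_\mot(\Qb,\Sym^kH(1))$. Its Beilinson regulator is the class of an element $x\in\Sym^kH_\C$ modulo $\Sym^kH_{\mathbb R}(1)$. Define $R^{i,j}_\infty(c)\in\C$ and $R_p^{i,j}(c)\in\C_p$ by
$$
x+\ol x=\sum_{i+j=k}R^{i,j}_\infty(c)\frac{e_1^ie_2^j}{j!},\qquad
\log r_p(c)=\sum_{i+j=k}R^{i,j}_p(c)\frac{e_1^ie_2^j}{j!}.
$$
Here $r_p$ is the \'etale regulator and $\log$ is the Bloch--Kato logarithm \cite{BlK}, taken over a large finite extension of $K_\p$ in $\C_p$. For $k=0$ and $a\in\Qb^\times$, the two regulators are $\log|a|^2$ and $\log_pa$; this fixes the signs. We extend both maps $\Qb$-linearly. They factor through the projection to $H^{i,j}$, and on $H^1_\mot(K,M_\chi)$ we denote them by $R_\infty$ and $R_p$.

Next we define the $p$-adic period. Over $\cO_{\C_p}$ the curves $E_\fa$ have good reduction. For $\fa$ prime to $\p$ they have the same formal group, which is a Lubin--Tate group for $K_\p$. Let $B$ be the associated open disc and $\partial$ the derivation dual to $\omega$. The torsion points of $B$ are the $\p$-power torsion points $x_t=\Omega t$, for $t\in K_\p/\cO_\p$. Fix a character $\varepsilon:K_\p/\cO_\p\to\Qb^\times$ which is non-trivial on $\p^{-1}$. By Cartier duality, for $y\in\cO_\p$ there is a homomorphism of formal groups $\kappa_y:B\to\widehat{\mathbb G}_m$ with $\kappa_y(x_t)=\varepsilon(ty)$. Define $\Omega_\p\in\C_p^\times$ by $\partial\kappa_y=(y/\Omega_\p)\kappa_y$. By \cite{ST} Theorems 2.3 and 3.6, the formula
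\begin{equation}\label{eq: Fourier}
f=\int_{\cO_\p}\kappa_y\,d\mu_f(y)
\end{equation}
is a bijection between rigid analytic functions $f$ on $B$ and locally $K_\p$-analytic distributions $\mu_f$ on $\cO_\p$. It satisfies $\mu_{\partial f}=(y/\Omega_\p)\mu_f$.

Let $\ff$ be an ideal prime to $\p$, and let $U_\ff$ be the group of elements $\equiv1\bmod\ff$ in $\prod_{\q\neq\p}\cO_\q^\times$. Let $\cX_j$ be the set of characters $\lambda:\A^\times/U_\ff\to\C_p^\times$ which are locally $K_\p$-analytic on $K_\p^\times$ and satisfy $\lambda(y)=\ol y^j$ on $K^\times$. A Hecke character $\chi$ of type $(i,j)$ and conductor dividing $\ff\p^\infty$ gives the point
$$
\chi^\flat(g)=\chi(g)g_\p^{-i}
$$
of $\cX_j$. Fix $\lambda_0\in\cX_j$. A function on $\cX_j$ is \emph{analytic} if it has the form $\lambda\mapsto\int_G(\lambda/\lambda_0)\,d\mu$ for a locally $K_\p$-analytic distribution $\mu$ on the ray class group $G=\A^\times/K^\times U_\ff$. These are the global functions on a rigid analytic curve with points $\cX_j$ (\cite{KS} Theorem B). For an idele $b$ with trivial components above $p$, put
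$$
\delta_b(\lambda)=(1-\lambda(b)^{-1})(1-|b|\lambda(b)^{-1}).
$$
We call a function $f$ on $\cX_j\setminus\{1\}$ a \emph{pseudo-distribution} if every $\delta_bf$ extends to an analytic function. By part (1) below, it can have a pole only when $j=0$, at the trivial character.

\begin{lemma}\label{lem: unique}
\textup{(1)} If $\lambda\in\cX_j$ and $\lambda\neq1$, then $\delta_b(\lambda)\neq0$ for some $b$.

\textup{(2)} An analytic function vanishing at $\chi^\flat$ for all critical $\chi$ is zero.
\end{lemma}

\begin{proof}
(1) A group is not the union of two proper subgroups. So if all $\delta_b(\lambda)$ vanish, then $\lambda=1$ or $\lambda=|\cdot|$ on the ideles away from $p$. Near $1$ in $(K\otimes\Q_p)^\times$, we then have $\lambda(y)=\ol y^j$ or $\lambda(y)=y\ol y^{j+1}$ respectively. Local $K_\p$-analyticity forces the first case with $j=0$. Then $\lambda$ is trivial on a dense subgroup.

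(2) Let $\lambda_0$ come from a character of type $(-1,j)$. The quotients $\chi^\flat/\lambda_0$ are then all the characters of $G$ which equal $y^r$ near $1$ for some integer $r\geq0$. They span the locally polynomial functions, which are dense.
\end{proof}

If $\p^m$ is the $\p$-part of the conductor of $\chi$, we put
$$
\cE(\chi)=\prod_{\q\mid\ff}(1-\chi(\q))\cdot
\begin{cases}1-(q\chi(\p))^{-1}&m=0,\\ q^{-m}\sum_t\chi(t)\varepsilon(t)&m>0,\end{cases}
$$
where $t$ runs over the classes of valuation $-m$ in $K_\p/\cO_\p$. The counterpart on $\cX_j$ of Perrin-Riou's conjecture is the following statement.

\begin{conjecture}\label{conj}
There is a pseudo-distribution $L_p$ on $\cX_j$ with the following values at the characters $\chi$ of type $(i,j)$ and conductor dividing $\ff\p^\infty$. If $\chi$ is critical, then
\begin{equation}\label{eq: critical}
\Omega_\p^{i-j}L_p(\chi^\flat)=\cE(\chi)\,\Pi_{i,j}\Lambda(\chi)\in\Qb.
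\end{equation}
If $\chi$ is non-critical, then there is $c_\chi\in H^1_\mot(K,M_\chi)$ with $R_\infty(c_\chi)\in\Pi_{i,j}\Lambda(\chi)\Qb^\times$ and
\begin{equation}\label{eq: noncritical}
\Omega_\p^{i-j}L_p(\chi^\flat)=\cE(\chi)\,\frac{\Pi_{i,j}\Lambda(\chi)}{R_\infty(c_\chi)}\,R_p(c_\chi).
\end{equation}
\end{conjecture}

\begin{remark}\label{rem: BK}
Suppose $p=\p\ol\p$ splits and $\ol\p\mid\ff$. Up to the conventions for periods and Gauss sums, \eqref{eq: critical} is then the interpolation formula of the Katz measure, so $L_p$ is the restriction of Katz's function. Let $\psi$ and $n>a>0$ be as in \cite{BK}. Take $\chi=\ol\psi^a\mathbf N^{n-a-1}$, and let $\ff$ be $\ol\p$ times its conductor. Then $M_\chi=M(\psi^a)(n)$ and
$$
\cE(\chi)=\Bigl(1-\frac{\psi(\p)^a}{p^n}\Bigr)\Bigl(1-\frac{\ol\psi(\ol\p)^a}{p^{a+1-n}}\Bigr).
$$
Thus \eqref{eq: noncritical} is the formula of \cite{BK}, written on the other side of the functional equation relating $\Lambda(\chi)$ to $\Gamma(n)L(\psi^a,n)$.
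\end{remark}

\section{Construction of the Eisenstein class}\label{sec: class}

Let $E=E_\fa$. Let $0\to H\to\sL\to\Q\to0$ be the extension on $E$ whose fiber at $x$ is the $1$-motive $[\Z\to E]$, $1\mapsto x$. A lift $z\in\C$ of $x$ gives a horizontal Betti section $[z]$ lifting $1$, and $[z+\gamma]=[z]+\gamma$ for a period $\gamma$. The bundle $\Fil^0\sL_\dR$ is spanned by $e_2$ and the real, single-valued $C^\infty$-section
\begin{equation}\label{eq: v}
v_\infty=[z]-ze_1-(\ol z/A)e_2.
\end{equation}
At a torsion point $x$ the $1$-motive splits canonically up to isogeny, and the splitting is $1_x=v_\infty(x)$.

Put $\Log^k=\Sym^k\sL$, with transition maps the derivations induced by $\sL\to\Q$. For a lift $v$ of $1$, the system $\exp(v)=(v^k/k!)_k$ is a basis of $\Log=\varprojlim\Log^k$ over $\prod_n\Sym^nH$. At a torsion point we use $\exp(1_x)$ to identify $x^*\Log$ with $\prod_n\Sym^nH$. If $f$ is an isogeny, or the translation $T_t$ by a torsion point, there is a canonical isomorphism $f_\#:\Log\cong f^*\Log$. It preserves the elements $\exp(1_x)$ and induces $f_*$ on $H$.

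\begin{theorem}[Beilinson--Levin \cite{BL}, Huber--Kings \cite{HK}]\label{thm: pol}
Let $D$ be a finite set of torsion points and $\alpha=\sum_{x\in D}\alpha(x)[x]$ a $\Q$-divisor of degree zero. Over any number field of definition, there is a unique class
$$
\pol_\alpha\in\varprojlim_kH^1_\mot(E\setminus D,\Log^k(1))
$$
with residue $\alpha(x)\exp(1_x)$ at each $x\in D$. The same residues characterize its Hodge and $p$-adic \'etale realizations.
\end{theorem}

By uniqueness, $\pol_\alpha$ is linear in $\alpha$, and is compatible with Galois conjugation and with pull-back by isogenies and torsion translations.

Let $\cS$ be the space of locally constant functions $\A\to\Qb$ with compact support, on which ideles act by $(g\varphi)(x)=\varphi(gx)$. Let $\cS^0$ be the subspace where $\varphi(0)=0$ and $\int\varphi=0$. For $\varphi\in\cS^0$ periodic under $\fa$, we define
$$
\alpha_\varphi=\sum_{y\in K/\fa}\varphi(y)[\Omega y],\qquad \Eis(\varphi)=0^*\pol_{\alpha_\varphi}.
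$$
This is independent of $\fa$, by compatibility with isogenies. Let $\Eis^{i,j}(\varphi)$ be the component in $H^1_\mot(\Qb,H^{i,j}(1))$. For $y\in K^\times$, the isomorphism $y:E_{y^{-1}\fa}\cong E_\fa$ gives $\Eis^{i,j}(y\varphi)=y^{-i}\ol y^{-j}\Eis^{i,j}(\varphi)$. Hence for non-critical $\chi$ we may form
$$
c(\varphi,\chi)=\int_{\A^\times/K^\times}\chi(g)\,\Eis^{i,j}(g\varphi)\,dg.
$$
Here $dg$ is the quotient of the Haar measure on $\A^\times$ giving $\widehat\cO_K^\times$ volume one, and the integral is a finite sum with rational weights. The dependence on $\varphi$ is governed by Tate's zeta integral
$$
Z(\varphi,\chi)=\Bigl(L(\chi,s)^{-1}\int_{\A^\times}\varphi(g)\chi(g)|g|^sdg\Bigr)\Big|_{s=0}\in\Qb.
$$

\begin{proposition}\label{prop: class}
There is a unique $c_\chi\in H^1_\mot(K,M_\chi)$ such that $c(\varphi,\chi)=Z(\varphi,\chi)c_\chi$ for all $\varphi\in\cS^0$.
\end{proposition}

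\begin{proof}
We have $c(g\varphi,\chi)=\chi(g)^{-1}c(\varphi,\chi)$. The operator $\Delta_b=(1-b)(1-|b|b)$ maps $\cS$ to $\cS^0$. Choose $b$ with $\delta_b(\chi^\flat)\neq0$. Then $\varphi\mapsto c(\Delta_b\varphi,\chi)/\delta_b(\chi^\flat)$ extends $c(\cdot,\chi)$ to $\cS$ with the same equivariance. By \cite{We2}, the linear forms on $\cS$ with this equivariance form a line spanned by $Z(\cdot,\chi)$. This gives $c_\chi$ over $\Qb$.

Let $\tau\in\mathrm{Gal}(\Qb/K)$ correspond to $g\in\A^\times$ under the arithmetically normalized reciprocity map. The main theorem of complex multiplication (\cite{Sh} Theorem 5.4) gives a unique isomorphism $E_\fa^\tau\cong E_{g^{-1}\fa}$ under which $\tau$ acts on torsion points by $g^{-1}$. Let $\iota_{\tau,g}:\tau^*H\cong H$ be the induced map. On $H^{i,j}$, the map $\chi(g)\iota_{\tau,g}$ is independent of the choice of $g$, and these maps form a continuous descent datum. On the $\ell$-adic realization of the descended motive, the arithmetic Frobenius at almost every $\q$ acts by $\chi(\q)$. Its Tate twist is by definition $M_\chi$. Since $\alpha_\varphi^\tau$ corresponds to $\alpha_{g\varphi}$, the resulting action of $\tau$ sends $\Eis^{i,j}(\varphi)$ to $\chi(g)\Eis^{i,j}(g\varphi)$. It therefore fixes $c(\varphi,\chi)$, and $c_\chi$ descends to $K$.
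\end{proof}

\section{Eisenstein class and Eisenstein--Kronecker series}

In this section we compute both regulators from one differential equation. Regard $\alpha$ as a periodic function on $\C$. For $z$ not above $D$ and $i,j\in\Z$, let
$$
S_{i,j}(z,s)=\sum_{y\in\C}\alpha(y)(z-y)^i(\ol z-\ol y)^j|z-y|^{-2s}.
$$
Since $\deg\alpha=0$, the function $\Gamma(s-\min(i,j))S_{i,j}(z,s)$ is entire in $s$ and smooth in $z$. Moreover $S_{i,j}$ becomes smooth at $z=y$ when the term for $y$ is removed (\cite{We1} VIII \S\S12--13). For $j\geq0$ we put
$$
E_{i,j}(z)=(-1)^{i+1}A^{-j}\lim_{s\to0}\Gamma(s-i)S_{i,j}(z,s).
$$
Termwise differentiation gives
\begin{equation}\label{eq: derivative}
\partial_zE_{i,j}=E_{i-1,j},\qquad \partial_{\ol z}E_{-1,j}=(j/A)E_{-1,j-1},
\end{equation}
the last expression being zero for $j=0$. The next two statements are forms of results of \cite{BL} (see also \cite{BKT}). We give proofs since the constants matter.

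\begin{lemma}\label{lem: xi}
There is a unique meromorphic differential $\xi$ with values in $\Fil^0\Log_\dR$ whose only poles are simple poles with residue $\alpha(x)\exp(1_x)$ at $x\in D$. It is defined over the field of definition of $E$, $D$ and $\cO_K\to\mathrm{End}(E)$, and
$$
\xi=\sum_{j\geq0}E_{-1,j}(z)\frac{e_2^j}{j!}\exp(v_\infty)\,dz.
$$
\end{lemma}

\begin{proof}
By \eqref{eq: v}, a section $\sum\beta_j(e_2^j/j!)\exp(v_\infty)$ is holomorphic if and only if $\partial_{\ol z}\beta_j=(j/A)\beta_{j-1}$. So the displayed form is holomorphic off $D$, and its singular terms give the stated residues. Suppose $(\beta_j)$ is a solution without poles. Its first non-zero member $\beta_j$ would be holomorphic, hence constant. Integrating $\partial_{\ol z}\beta_{j+1}$ over $E(\C)$ shows that this constant is zero. This proves uniqueness, and rationality follows by Galois descent.
\end{proof}

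\begin{proposition}\label{prop: Hodge}
For a torsion point $x\notin D$ and $i,j\geq0$, we have $R_\infty^{i,j}(x^*\pol_\alpha)=E_{i,j}(x)$.
\end{proposition}

\begin{proof}
The Hodge realization is an extension $0\to\Log(1)\to\sP\to\Q\to0$ of admissible variations. Since $\Fil^0(\Log(1))=0$, there is a unique lift $s_F$ of $1$ in $\Fil^0\sP$. For a local rational horizontal lift $s_B$, the section $\Phi=s_B-s_F$ represents the regulator at each point. By transversality and admissibility, $\nabla\Phi=-\nabla s_F$ has the properties in Lemma \ref{lem: xi}. Hence $\Psi=\Phi+\ol\Phi$ is a global real section of $\Log$ with $\nabla^{1,0}\Psi=\xi$.

By \eqref{eq: v} and \eqref{eq: derivative}, the section $\Psi'=\sum_{i,j\geq0}E_{i,j}(e_1^ie_2^j/j!)\exp(v_\infty)$ satisfies the same equation. It is real, because degree by degree its coefficient is
$$
-\frac d{ds}\Big|_{s=0}\sum_y\alpha(y)\exp\bigl((z-y)e_1+(\ol z-\ol y)e_2/A\bigr)|z-y|^{-2s}.
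$$
Thus $\Psi-\Psi'$ is a global horizontal section. It is killed by $\exp(\gamma)-1$ for every period $\gamma$, so it is zero.
\end{proof}

We now prove the $p$-adic counterpart. For any $\fa$, we write $B$ for the residue disc of the origin in the good model of $E_\fa$.

\begin{theorem}\label{thm: padic}
Suppose $D$ consists of non-zero points of order prime to $p$, and let $x_0\in E[p^\infty]$. There are rigid analytic functions $\Phi_{i,j}$ on $x_0+B$, for $i\in\Z$ and $j\geq0$, such that $\partial\Phi_{i,j}=\Phi_{i-1,j}$ and, at every torsion point $x$ of $x_0+B$,
$$
\Phi_{i,j}(x)=\begin{cases}E_{i,j}(x)\in\Qb&i<0,\\ R_p^{i,j}(x^*\pol_\alpha)&i\geq0.\end{cases}
$$
\end{theorem}

\begin{proof}
We may assume $D\neq\emptyset$. We work over a large finite extension $L$ of $K_\p$ over which $E$ has good reduction. Let $\fU$ be the smooth affine formal scheme obtained by removing the reduction of $D$ from the good model. Its generic fiber $\fU_L$ contains $x_0+B$.

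\emph{Step 1: the distribution relation.} Let $Q>1$ be a power of $p$ which fixes every point of $D$. Then $[Q]^{-1}\fU\subset\fU$ and $[Q]^*\alpha=\sum_{t\in E[Q]}T_t^*\alpha$. Identifying $T_t^*\Log$ with $\Log$, we obtain
\begin{equation}\label{eq: distribution}
[Q]^*\pol_\alpha=[Q]_\#\sum_{t\in E[Q]}T_t^*\pol_\alpha.
\end{equation}
The form $\xi$ satisfies the same relation, by Lemma \ref{lem: xi}. The component $k=0$ of $\pol_\alpha$ is an element $\theta\in\cO(E\setminus D)^\times\otimes\Q$ with divisor $\alpha$. Its absolute value on $\fU_L$ is a constant $C$, and \eqref{eq: distribution} gives $C=C^{Q^2}$. Hence $|\theta|=1$ on $\fU_L$.

\emph{Step 2: crystallinity.} Fix $k$, and let $0\to\Log^k(1)\to\sP\to\Q_p\to0$ be the \'etale realization of $\pol_\alpha$. Let $x$ be a classical point of $\fU_L$. The representation $V=x^*\Log^k(1)$ is crystalline, since $x^*\sL$ comes from a $p$-divisible group. Its Frobenius weights are $\leq-2$ and $\Fil^0D_\dR(V)=0$, so the exponential is an isomorphism $D_\dR(V)\cong H^1_f(V)$. In particular $H^1_f(V)\to H^1_f(\Q_p(1))$ is onto.

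Let $V'$ be the kernel of $V\to\Q_p(1)$. The graded pieces of $V'^\vee(1)$ are $\Sym^nH^1(E)$ for $1\leq n\leq k$. Hence $V'^\vee(1)$ has no invariants and zero tangent space, and $H^1_f(V'^\vee(1))=0$. By duality $H^1_f(V')=H^1(V')$ (\cite{BlK} \S3.8). The image of $[x^*\sP]$ in $H^1(\Q_p(1))$ is the Kummer class of the unit $\theta(x)$. It follows that $[x^*\sP]\in H^1_f(V)$, that is, $x^*\sP$ is crystalline.

We now use \cite{GY} Theorems 1.1 and 1.10. They state that a $\Z_p$-local system on the generic fiber of a smooth formal $\cO_L$-scheme is crystalline if it is so at every classical point. There is then an $F$-isocrystal on the special fiber whose value on the formal scheme is the bundle with connection $D_\dR$ of \cite{LZ}, and whose pull-back to a point is $D_\cris$ of the stalk. We apply this to a lattice in $\sP$. An $F$-isocrystal is constant on each residue disc. Therefore $D_\dR(\sP)$ has a horizontal section $s_\cris$ on $x_0+B$ whose value at each classical point $x$ is the unique Frobenius-invariant lift of $1$ in $D_\cris(x^*\sP)$.

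The comparison theorem for the $p$-divisible group of our $1$-motive identifies $D_\dR(\Log^k)$ with $\Log^k_\dR$, compatibly with filtrations, connections and the maps $f_\#$. As before, $1$ has a unique lift $s_F$ to $\Fil^0D_\dR(\sP)$, defined on all of $\fU_L$. The Bloch--Kato logarithm of a crystalline extension is the difference of its two splittings. So, for the appropriate sign, $\Phi=\pm(s_\cris-s_F)$ is an analytic section of $\Log^k_\dR$ on $x_0+B$ with
\begin{equation}\label{eq: Phi}
\Phi(x)=\log[x^*\sP].
\end{equation}
Its derivative is the restriction of $\xi_p=\mp\nabla s_F$, which by transversality is a differential on $\fU_L$ with values in $\Fil^0\Log^k_\dR$. These sections are compatible as $k$ varies.

\emph{Step 3: the equality $\xi_p=\xi$.} The formation of $\xi_p$ is additive in the extension and commutes with pull-back. Hence $\xi_p$ also satisfies \eqref{eq: distribution}. For $k=0$, both $\xi_p$ and $\xi$ equal $d\log\theta$. Suppose they agree in $\Log^{k-1}$, where $k\geq1$. Their difference in $\Log^k$ is then $e_2^k\beta$ with $\beta\in\Omega^1(\fU)[1/p]$, and \eqref{eq: distribution} gives
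$$
\beta=Q^k\,\Tr\,\beta.
$$
Here $\Tr$ is the trace on differentials for the finite flat map $[Q]:[Q]^{-1}\fU\to\fU$. It preserves integrality, so $\beta$ is infinitely divisible by $p$ in $\Omega^1(\fU)$. Hence $\beta=0$.

\emph{Step 4: coordinates.} As $\sL_\dR$ is unipotent, it has a horizontal section $\widetilde v$ on $x_0+B$ with $\widetilde v(x_0)=1_{x_0}$. For a torsion point $t\in B$, the difference $T_t^*\widetilde v-\widetilde v$ is a constant in $H_\dR\otimes\C_p$. It is additive in $t$, hence zero. Let $v$ be the projection of $\widetilde v$ to $\Fil^0$ along $e_1$. By \eqref{eq: v}, any lift of $1$ in $\Fil^0$ has derivative $-e_1\omega$ modulo $e_2$. Thus
\begin{equation}\label{eq: padic v}
\nabla v=-e_1\omega,\qquad v(x)=1_x\quad\text{for all torsion points }x\in x_0+B.
\end{equation}
Define $\Phi_{i,j}$ for $i\geq-1$ by
$$
\Phi=\sum_{i,j\geq0}\Phi_{i,j}\frac{e_1^ie_2^j}{j!}\exp(v),\qquad
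\xi=\sum_{j\geq0}\Phi_{-1,j}\frac{e_2^j}{j!}\exp(v)\,\omega,
$$
and for $i<-1$ by differentiation. The equation $\nabla\Phi=\xi$ gives $\partial\Phi_{i,j}=\Phi_{i-1,j}$, and \eqref{eq: Phi} gives the values for $i\geq0$.

At a torsion point $x$, with lift $z_0\in\C$, the conditions \eqref{eq: padic v} determine the Taylor series of $v$ over $\Qb$. It is therefore the Taylor series of the holomorphic section $v_\infty+(\ol z-\ol z_0)e_2/A$. So the Taylor series of $\Phi_{-1,j}$ is defined over $\Qb$, and is that of the holomorphic function
$$
\sum_{l\leq j}\binom jl\Bigl(\frac{\ol z_0-\ol z}A\Bigr)^{j-l}E_{-1,l}(z).
$$
Applying $\partial_z^{-i-1}$ at $z_0$ gives the values for $i<0$.
\end{proof}

\section{Special values of Hecke $L$-functions}

For $\varphi\in\cS^0$, let $E_{i,j}(\varphi)$ be the value $E_{i,j}(0)$ for the divisor $\alpha_\varphi$.

\begin{proposition}\label{prop: L}
For any $\chi$ of type $(i,j)$, critical or not, we have
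$$
\int_{\A^\times/K^\times}\chi(g)E_{i,j}(g\varphi)\,dg=(-1)^{j+1}Z(\varphi,\chi)\,\Pi_{i,j}\Lambda(\chi).
$$
\end{proposition}

\begin{proof}
By definition,
$$
E_{i,j}(\varphi)=(-1)^{j+1}\Pi_{i,j}\lim_{s\to0}\Gamma(s-i)\sum_{y\in K^\times}\varphi(y)y^i\ol y^j(y\ol y)^{-s}.
$$
For large $\mathrm{Re}(s)$, unfolding gives
$$
\int_{\A^\times}\varphi(g)\chi(g)|g|^sdg=\int_{\A^\times/K^\times}\chi(g)|g|^s\sum_{y\in K^\times}\varphi(gy)y^i\ol y^j(y\ol y)^{-s}\,dg.
$$
The last integral is a finite sum. We continue it analytically, multiply by $\Gamma(s-i)$ and let $s\to0$.
\end{proof}

Together with Propositions \ref{prop: class} and \ref{prop: Hodge}, this gives Deninger's theorem \cite{Den} in the following normalization.

\begin{corollary}\label{cor: Deninger}
For non-critical $\chi$, we have $R_\infty(c_\chi)=(-1)^{j+1}\Pi_{i,j}\Lambda(\chi)\neq0$.
\end{corollary}

\section{The main result}

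We treat critical and non-critical characters together. For $\varphi\in\cS^0$, put
$$
P_{i,j}(\varphi)=E_{i,j}(\varphi)\quad(i<0),\qquad P_{i,j}(\varphi)=R_p^{i,j}(\Eis(\varphi))\quad(i\geq0).
$$
Let $\varphi^p$ be a test function on the adeles away from $p$, with $\varphi^p(0)=0$ and $\int\varphi^p=0$. A test function $\varphi'$ on the adeles away from $\p$ is \emph{admissible} if it has the form $\varphi^p$ when $p$ does not split, or $\varphi^p\otimes\varphi_{\ol\p}$ when $p$ splits. For a locally constant $h:\cO_\p^\times\to\Qb$, extended by zero, put $\widehat h(t)=\int h(y)\varepsilon(ty)\,dy$, where $\cO_\p$ has volume one.

\begin{proposition}\label{prop: distribution}
For admissible $\varphi'$ and $j\geq0$, there is a locally $K_\p$-analytic distribution $\mu_{j,\varphi'}$ such that, for all $h$ and all $i\in\Z$,
$$
\Omega_\p^{i+1}\int_{\cO_\p^\times}h(y)y^{-i-1}d\mu_{j,\varphi'}(y)=P_{i,j}(\varphi'\otimes\widehat h).
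$$
\end{proposition}

\begin{proof}
Choose $\fa$ prime to $\p$ under which $\varphi'$ is periodic, and put $\fa_p=\fa\otimes\Z_p$. The divisor on $E_\fa$ attached to $\varphi^p\otimes1_{\fa_p}$ satisfies the hypothesis of Theorem \ref{thm: padic}. Its pull-back under translation by the $p$-power torsion point $\Omega t$ is attached to $\varphi^p\otimes1_{-t+\fa_p}$. Define functions on $B$ by $F_{i,j}=\Phi_{i,j}$ if $p$ does not split, and by
$$
F_{i,j}(x)=\sum_{t\in K_{\ol\p}/\fa_{\ol\p}}\varphi_{\ol\p}(t)\,\Phi_{i,j}(x-\Omega t)
$$
if $p$ splits. By Theorem \ref{thm: padic}, we have $F_{i,j}(x_{-t})=P_{i,j}(\varphi'\otimes1_{t+\cO_\p})$ for $t\in K_\p/\cO_\p$. On $\cO_\p$ we have the finite expansion $h(y)=\sum_t\widehat h(t)\varepsilon(-ty)$. Hence \eqref{eq: Fourier} gives
$$
\int h\,d\mu_{F_{i,j}}=P_{i,j}(\varphi'\otimes\widehat h).
$$
Put $\mu_{j,\varphi'}=\mu_{F_{-1,j}}$. Since $\partial F_{i,j}=F_{i-1,j}$, the distribution $\mu_{F_{i,j}}$ equals $(\Omega_\p/y)^{i+1}\mu_{j,\varphi'}$ on $\cO_\p^\times$.
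\end{proof}

Let $\varphi_\ff=\bigotimes_{\q\neq\p}\varphi_\q$, where $\varphi_\q=1_{\cO_\q}$ for $\q\nmid\ff$, and $\varphi_\q=[\cO_\q^\times:1+\ff\cO_\q]\,1_{1+\ff\cO_\q}$ for $\q\mid\ff$. Let $\Sigma$ be a set of representatives, with $g_\p=1$, of the finite group $\A^\times/K^\times U_\ff\cO_\p^\times$. For $g\in\Sigma$ the function $g\Delta_b\varphi_\ff$ is admissible.

\begin{definition}\label{def: I}
We define an analytic function on $\cX_j$ by
$$
I_b(\lambda)=(-\Omega_\p)^{j+1}\frac{\mathrm{vol}(\A^\times/K^\times)}{\#\Sigma}\sum_{g\in\Sigma}\lambda(g)\int_{\cO_\p^\times}\lambda(y)y^{-1}d\mu_{j,g\Delta_b\varphi_\ff}(y).
$$
\end{definition}

\begin{theorem}\label{thm: main}
Conjecture \ref{conj} holds for every imaginary quadratic field $K$, every prime $p$, every $\ff$ prime to $\p$ and every $j\geq0$. More precisely, there is a unique pseudo-distribution $L_p$ satisfying \eqref{eq: critical}, and it satisfies \eqref{eq: noncritical} for every non-critical $\chi$ of conductor dividing $\ff\p^\infty$, with the class $c_\chi$ of Proposition \ref{prop: class}.
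\end{theorem}

\begin{proof}
Let $\chi$ have type $(i,j)$, let $h=\chi|_{\cO_\p^\times}$, and put $\varphi=\Delta_b\varphi_\ff\otimes\widehat h$. For a unit $y$ we have $\widehat h(yt)=\chi(y)^{-1}\widehat h(t)$. So $\chi(g)P_{i,j}(g\varphi)$ is invariant under $K^\times U_\ff\cO_\p^\times$, and Proposition \ref{prop: distribution} gives
$$
\Omega_\p^{i-j}I_b(\chi^\flat)=(-1)^{j+1}\int_{\A^\times/K^\times}\chi(g)P_{i,j}(g\varphi)\,dg.
$$
We claim that $Z(\varphi,\chi)=\delta_b(\chi^\flat)\cE(\chi)$. The operator $\Delta_b$ contributes $\delta_b(\chi^\flat)$. At $\q\mid\ff$ the local integral is $1$, which contributes $1-\chi(\q)$. If $m=0$, then $\widehat h=1_{\cO_\p}-q^{-1}1_{\p^{-1}\cO_\p}$, which contributes $1-(q\chi(\p))^{-1}$. If $m>0$, then $\widehat h$ is supported in valuation $-m$, where $\chi\widehat h$ is the constant $q^{-m}\sum_t\chi(t)\varepsilon(t)$. This proves the claim.

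Propositions \ref{prop: L} and \ref{prop: class} now give
\begin{equation}\label{eq: I}
\Omega_\p^{i-j}I_b(\chi^\flat)=\delta_b(\chi^\flat)\cE(\chi)\cdot
\begin{cases}\Pi_{i,j}\Lambda(\chi)&i<0,\\ (-1)^{j+1}R_p(c_\chi)&i\geq0.\end{cases}
\end{equation}
The first case and Lemma \ref{lem: unique}\,(2) show that $\delta_{b'}I_b=\delta_bI_{b'}$ for all $b,b'$. By Lemma \ref{lem: unique}, the quotients $I_b/\delta_b$ therefore define a pseudo-distribution $L_p$, and it is the only one satisfying \eqref{eq: critical}. The second case and Corollary \ref{cor: Deninger} give \eqref{eq: noncritical}.
\end{proof}

Let $h_K$ be the class number and $N>0$ a multiple of $h_K\,\#\cO_K^\times$. Define an unramified character $\eta$ of type $(N,0)$ by $\eta(g)=a^{N/h_K}$, where $a$ generates the $h_K$-th power of the ideal of $g$.

\begin{corollary}\label{cor: nonzero}
Fix $p$ and $j$. Then $R_p(c_\chi)\neq0$ for all but finitely many non-critical characters $\chi$ of a given conductor and of type $(i,j)$, $i\geq0$.
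\end{corollary}

\begin{proof}
These characters lie in finitely many cosets $\chi\eta^\Z$. Take for $b$ a uniformizer at a prime not above $p$. If $N$ is sufficiently divisible, then $\eta^\flat$ is close to $1$ in the Banach algebra of functions on $G$ which are analytic on the cosets of a fixed small open subgroup. So $r\mapsto I_b((\chi\eta^r)^\flat)$ is a power series converging on $\Z_p$. For $r\ll0$, the value $L(\chi\eta^r,0)$ is an absolutely convergent Euler product, and the other factors in \eqref{eq: I} are non-zero. Hence the series is non-zero and has finitely many zeros in $\Z_p$. We conclude by the second case of \eqref{eq: I}.
\end{proof}

\section{The cyclotomic variable}\label{sec: cyc}

For split $p$, the functions $L_p$ for different $j$ come from a single measure (Remark \ref{rem: BK}). For non-split $p$ we prove the following. Let $\varpi$ be a uniformizer of $K_\p$.

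\begin{theorem}\label{thm: two}
Suppose $p$ does not split in $K$. Let $\chi_0$ have conductor dividing $\ff\p^\infty$, with exponent $m>\max(1,\mathrm{ord}_\p\sqrt{-d})$ at $\p$. (For odd $p$ this means $m\geq2$.) If $N$ is sufficiently divisible, there is a power series converging on $\Z_p^2$ whose value at $(r,r')\in\Z\times\Z_{\geq0}$ is $\varpi^{mj}L_p(\chi^\flat)$, where $\chi=\chi_0\eta^r\ol\eta^{r'}$ has type $(i,j)$.
\end{theorem}

Thus one analytic function of two variables takes both the values \eqref{eq: critical} and \eqref{eq: noncritical}. Since $\eta\ol\eta=\mathbf N^N$, its restriction to $r=r'$ interpolates the $p$-adic regulators of Tate twists.

\begin{proof}
Rescaling $\Omega$ does not change $L_p$, so we may assume that $\omega$ generates the invariant differentials of the good model. Let $B(\rho)\subset B$ be the closed disc of radius $\rho$, and let $\rho_1=|\varpi|^{1/(q-1)}$ be the radius of the $\p$-torsion points. We have $|\Omega_\p|=p^{1/(p-1)}\rho_1$ (\cite{ST} Lemma 3.4). Put $C=|\varpi^m\Omega_\p|^{-1}$. Then $C>p$ if $p$ is inert, and $C=p^{m/2}\rho_1>1$ if $p$ is ramified.

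Choose $b$ with $\delta_b(\chi_0^\flat)\neq0$. For $N$ sufficiently divisible, $\delta_b(\chi^\flat)^{-1}$ and the $\chi(g)$ for $g\in\Sigma$ are convergent power series in $(r,r')$. The function $h=\chi|_{\cO_\p^\times}$ does not depend on $(r,r')$. Expanding it as in Proposition \ref{prop: distribution}, we are reduced to the integrals
\begin{equation}\label{eq: integral}
(\varpi^m\Omega_\p)^j\int_{\cO_\p^\times}y^{-i-1}d\mu_f,\qquad f(x)=\Phi_{-1,j}(x_t+x),
\end{equation}
where $t$ has valuation $-m$. We keep the notation of the proof of Theorem \ref{thm: padic}.

\emph{Step 1: integral coordinates.} The lifts of $1$ in $\Fil^0\sL_\dR$ form the universal vector extension $E^\natural$, whose torsion points are the $1_x$. It has a canonical integral model, whose vector part is generated by $e_2$. Choose an integral section $s$ of it over $\fU$ with $s(0)=1_0$. Write $v=s+ue_2$ on $B$, and $\xi=\sum g_l(e_2^l/l!)\exp(s)\,\omega$ on $\fU_L$. Then
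\begin{equation}\label{eq: binomial}
\Phi_{-1,j}=(-u)^j\sum_{l\geq0}\binom jl(-u)^{-l}g_l.
\end{equation}
We have $[Q]_\#s=[Q]^*s+we_2$ with $w$ integral, so the distribution relation reads
$$
g_n\omega=\sum_{l\leq n}\binom nlQ^l\,\Tr(w^{n-l}g_l\omega).
$$
By induction, the supremum norms satisfy $\|g_n\|\leq\|g_0\|$ for all $n$.

\emph{Step 2: the size of $u$.} Suppose $p^nx_t=0$. Modulo $p^n$, the extension $E^\natural$ is the push-out of $0\to E[p^n]\to E\to E\to0$ by the Hodge--Tate map (\cite{MM} Chapter I, \S1). Hence $p^nu(x_t)\omega$ is congruent modulo $p^n$, up to a unit, to $d\log$ of the character of $E[p^n]$ defined by the Weil pairing with $x_t$. This character is the restriction of some $\kappa_y$ with $|y|=|p^nt|$. Since $C>1$, we get $|u(x_t)|=C$.

Write $e_1=e'+ce_2$ with $e'$ in the integral lattice of $H_\dR$. This lattice is stable under $\cO_K$, so $|c|\leq|\sqrt{-d}|^{-1}$. The form $\nabla s$ is integral, being up to sign the pull-back of the Maurer--Cartan form of $E^\natural$. From \eqref{eq: padic v} we get, in a formal parameter $T$,
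$$
u=-c\log_E(T)+\sum_{n\geq1}a_nT^n/n,\qquad |a_n|\leq1.
$$
On $B(\rho_1)$ we have $|\log_E|\leq\rho_1$. The number $\sup_n\rho_1^n/|n|$ is less than $p$ if $p$ is inert, and equals $p^{1/2}\rho_1$ if $p$ is ramified. By the hypothesis on $m$, the supremum of $|u|$ on $B(\rho_1)$ is therefore less than $C$. The same holds on $B(\rho)$ for some $\rho>\rho_1$ with $\rho^q<\rho_1$.

As $v$ is invariant under torsion translations and $s$ is integral, we have $|u(x_t+x)-u(x_t)-u(x)|\leq1$. Hence $\|u/u(x_t)-1\|<1$ on $x_t+B(\rho)$. The sum in \eqref{eq: binomial} is thus a Mahler series in $j$ whose coefficients decrease geometrically on this disc, and such a series is locally analytic. So $f/(-u(x_t))^j$ extends to a locally analytic function of $j\in\Z_p$ with values in $\cO(B(\rho))$.

\emph{Step 3: the variable $i$.} Let $a$ run over representatives of $\cO_\p/\p$. Decomposing under translation by $E[\p]$, we may write any $f\in\cO(B)$ as $\sum_a\kappa_a\cdot(f_a\circ[\varpi])$, with $\|f_a\|_{B(\rho^q)}\leq|q|^{-1}\|f\|_{B(\rho)}$. For $k\in\Z$, expanding $(a+\varpi y)^k$ gives
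$$
\int_{\cO_\p^\times}y^kd\mu_f=\sum_{a\notin\p}a^k\sum_{n\geq0}\binom kn(\varpi\Omega_\p/a)^n(\partial^nf_a)(0).
$$
On $B(\rho^q)$ the function $\log_E$ is an isometric coordinate. Cauchy's estimate gives
$$
|(\varpi\Omega_\p)^n(\partial^nf_a)(0)|\leq|n!|\,p^{n/(p-1)}(\rho_1/\rho)^{qn}\|f_a\|_{B(\rho^q)},
$$
and $|n!|\,p^{n/(p-1)}\leq pn$ for $n\geq1$. So each inner sum is a locally analytic function of $k\in\Z_p$ with values in the continuous dual of $\cO(B(\rho))$.

Finally, $a$ and $\varpi^m\Omega_\p u(x_t)$ are units, so their $N$-th powers are close to $1$ when $N$ is sufficiently divisible. Pairing the two families, we see that \eqref{eq: integral} is a convergent power series in $(r,r')$.
\end{proof}

At a prime of good reduction, the cyclotomic statement follows by combining Proposition \ref{prop: class} with theorems of Kings and Perrin-Riou. This route is known to experts; compare Gealy \cite{Ge} for modular forms. Let $\chi_0$ have type $(0,a)$ with $a>0$, and put $\chi_n=\chi_0\mathbf N^n$. Let $V(1)$ be the $p$-adic realization of $M_{\chi_0}$. Write the period $\Omega$ as $\gamma_1+\gamma_2$ in $H^{1,0}\oplus H^{0,1}$. Sending $\gamma_1\gamma_2$ to the standard generator of $\Z_p(1)$ identifies the realization of $M_{\chi_n}$ with $V(n+1)$. Put $\mathbf D=\bigoplus_{\q\mid p}D_\cris(K_\q,V)$, with Frobenius $\phi$, and regard $\log r_p(c_{\chi_n})$ as an element of $\mathbf D$.

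\begin{theorem}\label{thm: cyc}
Suppose $p$ is odd and prime to $d$ and to the conductor of $\chi_0$. There is a tempered distribution $\mu$ on $\Z_p^\times$ with values in $\mathbf D$ such that, for all $n\geq0$,
$$
\int_{\Z_p^\times}w^nd\mu=(n+a)!\prod_{\q\mid p}(1-\chi_n(\q))\cdot\frac{1-p^{-n-1}\phi}{1-p^n\phi^{-1}}\,\log r_p(c_{\chi_n}).
$$
\end{theorem}

By Corollary \ref{cor: Deninger}, the factor $(n+a)!$ is, up to sign, $\Lambda(\chi_n)$ divided by the Beilinson regulator of $c_{\chi_n}$ in the Betti basis $\gamma_1^n\gamma_2^{n+a}$.

\begin{proof}
Put $\cO_p=\cO_K\otimes\Z_p$. Let $b$ be the part away from $p$ of an element of $K^\times$ of norm one and infinite order which is prime to $p$. Let $\ff$ be the conductor of $\chi_0$, and let $\varphi^p$ be the part of $\Delta_b\varphi_\ff$ away from $p$. For $\varphi=\varphi^p\otimes1_{\cO_p^\times}$, we have
$$
Z(\varphi,\chi_n)=(1-\chi_0(b)^{-1})^2\prod_{\q\mid p}(1-\chi_n(\q)),\qquad \chi_0(b)\neq1.
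$$
Let $\alpha$ be the divisor of $\varphi^p\otimes1_{\cO_p}$ on $E_\fa$, with $\fa$ prime to $p$. We work over a large number field $F$. By \eqref{eq: distribution}, a power of $\theta$ is a function compatible with the norms for $[Q]$. Its Kummer classes on $E[Q^r]$, for varying $r$, define $\nu\in H^1(F,\Z_p[[\cO_p]](1))\otimes\Q$, where $T_pE=\cO_p\Omega$. Kings's theorem \cite{Ki} states that
$$
r_p\bigl(\Eis(\varphi^p\otimes1_{\cO_p})\bigr)=\int_{\cO_p}\exp(y\gamma_1+\ol y\gamma_2)\,d\nu(y).
$$
Indeed, the Kummer classes of $\theta$ on the coverings $[Q^r]$ of $E\setminus D$ define a $\Log(1)$-valued class with the residues of $\pol_\alpha$. For an ideal $\mathfrak n\mid p$, the function $\theta$ is the norm of its analogue on $E_{\fa\mathfrak n}$. So the same formula holds with $\mathfrak n\cO_p$ in place of $\cO_p$, and hence, by inclusion and exclusion, with $\cO_p^\times$.

Push $\nu|_{\cO_p^\times}$ forward by the equivariant map $y\mapsto(\ol y\gamma_2)^a\otimes[y\ol y]$, and corestrict to $K$. By the proof of Proposition \ref{prop: class}, $c(\varphi,\chi_n)$ is a fixed rational multiple of the corestriction of $\Eis^{n,n+a}(\varphi)$. After scaling, we obtain a cyclotomic Iwasawa class with components
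$$
z_{n+1}=n!\,(n+a)!\prod_{\q\mid p}(1-\chi_n(\q))\,r_p(c_{\chi_n})\in H^1(K,V(n+1)).
$$
The representation $\mathrm{Ind}_K^\Q V$ is crystalline at $p$ with Hodge--Tate weights $0$ and $a$. The eigenvalues of $\phi$ have complex absolute value $p^{-a/2}$, so it has no trivial quotient at $p$ and $1-p^n\phi^{-1}$ is invertible. Perrin-Riou's regulator (see \cite{LVZ} Theorem 3.1.1) therefore attaches to our class a tempered distribution whose value at the $(-n-1)$-th power of the cyclotomic character is
$$
\frac{(-1)^n}{n!}\,\frac{1-p^{-n-1}\phi}{1-p^n\phi^{-1}}\,\log z_{n+1}.
$$
Multiplying it by $w^{-1}$ and substituting $w\mapsto-w^{-1}$ gives $\mu$.
\end{proof}

\begin{remark}
At non-split primes, Theorems \ref{thm: two} and \ref{thm: cyc} leave open the cyclotomic interpolation for some small conductors, notably for tamely ramified characters. Theorem \ref{thm: main} applies to these characters as well.
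\end{remark}

\end{document}
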